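\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Mel}{\mathfrak{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
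\DeclareMathOperator{\End}{End}

\begin{document}

\title{Hadamard roots and difference equations of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a linear difference equation over $\C(s)$ is of geometric origin as soon as one of its tensor powers is. It follows that the Bombieri--Dwork conjecture holds for a $G$-function $\sum a_nx^n$ if it holds for $\sum a_n^kx^n$ for a single $k\geq1$. We also solve, for difference equations, the lifting problem which Serre raised for motives. In particular, geometric difference equations with values in a special orthogonal group have geometric spin lifts after doubling the step. The proof uses the Langlands correspondence for $GL_n$ over $\F_q(x)$. From the tensor power we build a Hecke operator whose eigenvalues are small except at the roots, and we find a root in the cohomology of the variety which computes the trace of a high power of this operator.
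\end{abstract}

\section{Introduction}

The goal of this paper is to show that geometric origin survives the extraction of tensor roots of difference equations. A \emph{difference module} is a finite-dimensional $\C(s)$-vector space with a bijection $\tau$ which is semilinear for $s\mapsto s+1$. We call it \emph{geometric} if it is a direct sum of Mellin transforms of irreducible regular holonomic $\cD$-modules of geometric origin on $\Gm$.

\begin{thm}\label{main}
Let $V$ be a difference module over $\C(s)$ and let $k\geq1$. If $V^{\otimes k}$ is geometric, then $V$ is geometric.
\end{thm}

The solutions of geometric difference modules are Mellin transforms of periods, the motivic Gamma functions of Golyshev and Bloch--Vlasenko \cite{BV}. On generating series, the tensor product becomes the Hadamard product. This gives the following statement.

\begin{thm}\label{gfunctions}
Let $f=\sum a_nx^n$ be a $G$-function and let $k\geq1$. Suppose that every irreducible factor of the minimal differential operator of $\sum a_n^kx^n$ is a factor of a Picard--Fuchs operator. Then the same holds for $f$.
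\end{thm}

Theorem \ref{main} also produces new geometric objects. Let $G$ be a connected reductive group over $\C$ and let $A\in G(\C(s))$. We call $A$ geometric if the system $y(s+1)=r(A(s))y(s)$ defines a geometric difference module for every representation $r$ of $G$. One faithful $r$ suffices. For $m\geq1$ we put
\[
A^{[m]}(s)=A(ms+m-1)\cdots A(ms+1)A(ms).
\]

\begin{thm}\label{lifting}
Let $\tilde G\to G$ be a central extension by $\Gm$, and let $\nu$ be a character of $\tilde G$ whose restriction to the kernel is $z\mapsto z^m$ with $m\geq1$. If $A\in G(\C(s))$ is geometric, then $A^{[m]}$ lifts to a geometric element of $\tilde G(\C(s))$.
\end{thm}

Such a character $\nu$ always exists. For $GSpin\to SO$ we can take $m=2$, and the theorem is then a Kuga--Satake construction for difference equations, with no condition on Hodge numbers.

The Bombieri--Dwork conjecture predicts that the conclusion of Theorem \ref{gfunctions} holds for every $G$-function; see \cite{An}. Theorem \ref{lifting} is the analogue of a question of Serre on motivic Galois groups \cite[\S8]{Se}, in the form studied by Patrikis \cite{Pa}. We do not prove the full Bombieri--Dwork conjecture, and we do not answer Serre's question for motives over a field.

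When $V$ has rank one, Theorem \ref{main} follows from the classification of such modules by products of Gamma functions \cite{LS}. In higher rank, the general methods for proving that a given local system is of geometric origin require it to be rigid, or to be of small rank. Katz \cite{K1} treats rigid local systems on the line, and F\ae rgeman \cite{Fa} treats rigid $G$-local systems on curves; see \cite{MeW} for a recent result in rank three. We assume nothing about the rank or the rigidity of the local system underlying $V$, and to our knowledge the three theorems are new.

The idea that Hecke operators can force their eigenvalue to be of geometric origin is used by F\ae rgeman, in the setting of the geometric Langlands program. We work instead with automorphic functions, and regard Hecke operators as counting points uniformly in $q$, as Kontsevich does in \cite{Ko}. We pass to finite fields in order to apply L.~Lafforgue's theorem \cite{Laf}, as Esnault and Groechenig do in \cite{EG}. Our way of isolating one form is an instance of amplification \cite{DFI}, with weights of the kind proposed by Langlands in \cite{Lan}.

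Here is a sketch of the proof. We reduce to an irreducible perverse sheaf $\cM=j_*\cL[1]$ on $\Gm$, where $\cL$ is a local system of rank $n$ on an open subset $U$, such that the convolution power $\cM^{*k}$ is of geometric origin. We show that a convolution root is unique up to translation. This implies that the reduction of $\cL$ modulo a large prime is defined over a finite field, so it corresponds to a cusp form on $GL_n$ over $\F_q(x)$.

Using only the constituents of $\cM^{*k}$, we then write down a Hecke operator $H$ with the following properties.
\begin{itemize}
\item It vanishes on the non-tempered spectrum.
\item Its eigenvalue at $\cL$ has absolute value $1+O(q^{-1/2})$.
\item Away from the twists of the translates of $\cL$, its eigenvalues are $O(q^{-1/2})$.
\end{itemize}
The relevant spectral measure has mass $O(q^c)$ for a fixed $c$. For $d>c$, a truncated trace of $(H^*H)^dT_yT_{y'}^*$ is therefore governed by the translates of $\cL\boxtimes\cL^\vee$, as a function of $(y,y')\in U\times U$. The same trace counts chains of modifications of vector bundles on $\mathbb P^1$. These chains form varieties which are defined in characteristic zero, and we conclude that a translate of $\cL\boxtimes\cL^\vee$ occurs in their cohomology.

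\section{Sheaves on the multiplicative group}

\subsection{Geometric origin}\label{origin}

All varieties are quasi-projective. An irreducible perverse sheaf on a complex variety $X$ is \emph{geometric} if it is a constituent of ${}^p\cH^i(Rf_!\C)$ for some morphism $f:Y\to X$ and some $i$. A complex is geometric if all constituents of its perverse cohomology sheaves are. We use the same word for the corresponding regular holonomic $\cD$-modules.

By resolution of singularities and induction on $\dim Y$, we may take $Y$ smooth and $f$ projective. By the decomposition theorem \cite[6.2.5]{BBD}, a geometric irreducible perverse sheaf is then a shifted direct summand of $Rf_*\C$. Hence geometric complexes are stable under the Verdier duality $\DD$, and, by base change and the K\"unneth formula, under $g^*$, $Rg_!$ and $\otimes$. An irreducible local system is geometric if and only if, on a dense open subset, it is a summand of the cohomology of a smooth projective family. Its intermediate extensions are then geometric too.

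We use the method of \cite[6.1.8--6.1.10]{BBD} to pass to positive characteristic. Suppose we are given finitely many complex varieties, morphisms and $l$-adic complexes, and finitely many expressions in them formed with the six operations. Then these data spread out to a strictly henselian discrete valuation ring in $\C$ with residue field $\bar\F_p$, which can be chosen to contain any given finitely generated ring. There are equivalences between full subcategories of the derived categories of the two fibers. These subcategories contain the given complexes and are closed under perverse cohomology and subquotients. The equivalences are $t$-exact and compatible with the given expressions. We call such a choice a \emph{reduction}. The reduction of a geometric irreducible perverse sheaf comes from a pure perverse sheaf over a finite field \cite[6.2.6]{BBD}.

\subsection{Convolution}

In the rest of this section the base field is $\C$ or $\bar\F_p$. We recall the following from \cite{GL} and \cite[Chapters 2 and 3]{K3}. For a perverse sheaf $P$ on $\Gm$, the number $\dim P=\chi(\Gm,P)$ is non-negative. If it is zero, $P$ is \emph{negligible}. The irreducible negligible objects are the shifted Kummer sheaves $\cK_\chi[1]$, where $\cK_\chi$ is any tame local system of rank one on $\Gm$. The quotient by negligible objects is a neutral Tannakian category under convolution, and $\dim$ is its dimension function.

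Its semisimple objects are represented by semisimple perverse sheaves with no negligible summand, which we call \emph{reduced}. For reduced $P$ and $P'$, the images of $P\boxtimes P'$ under $R\mathrm{mult}_!$ and $R\mathrm{mult}_*$ are perverse. The product $P*P'$ is the image of the first in the second. It is reduced, because tensor products of semisimple representations are semisimple in characteristic zero. The unit is $\delta_1$, the dual of $P$ is $\mathrm{inv}^*\DD P$, and convolution with $\delta_\zeta$ is translation by $\zeta$.

We call $P$ \emph{moderate} if it is reduced and tamely ramified at $0$ and $\infty$. A convolution of moderate objects is moderate. Indeed, by \cite{RL} its wild part at $0$ or $\infty$ is a sum of bi-exact local convolutions, each involving the wild part of one factor at $0$ or $\infty$.

For moderate $P$, the Grothendieck--Ogg--Shafarevich formula reads
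\begin{equation}\label{gos}
\dim P=\sum_{v\in\Gm}a_v(P).
\end{equation}
Here $a_v$ is additive, is the Artin conductor at $v$ for a middle extension, and is $1$ for $\delta_v$. We write $\rk P$ for the generic rank of $P$.

\begin{lem}\label{rank}
Let $P$ and $P'$ be moderate, with generic local systems $\mathcal P$ and $\mathcal P'$. For general $t\in\Gm$, let $i_0$ and $i_\infty$ be the dimensions of the inertia invariants of $\mathcal P\otimes(t/x)^*\mathcal P'$ at $0$ and $\infty$. Then
\[
\rk(P*P')=\rk P\cdot\dim P'+\rk P'\cdot\dim P-i_0-i_\infty.
\]
\end{lem}

\begin{proof}
Let $C_t=P\otimes(t/x)^*P'$. For general $t$, the stalks at $t$ of the two convolutions are $R\Gamma_c(\Gm,C_t)$ and $R\Gamma(\Gm,C_t)$. By perversity, both are concentrated in degree $-1$. The two factors of $C_t$ have no common singularity in $\Gm$. So the Grothendieck--Ogg--Shafarevich formula gives
\[
\dim H_c^{-1}(\Gm,C_t)=\rk P\cdot\dim P'+\rk P'\cdot\dim P.
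\]
Since $H^{-2}(\Gm,C_t)=0$, the kernel of $H_c^{-1}\to H^{-1}$ is the sum of the inertia invariants at $0$ and $\infty$.
\end{proof}

\subsection{Uniqueness of roots}

For the next lemma, compare \cite[Chapter 8]{K3}. We give a proof because we need it for sheaves which are not yet known to be defined over a finite field.

\begin{lem}\label{punctual}
A moderate object whose Tannakian group is finite is punctual.
\end{lem}

\begin{proof}
It is enough to treat the object $R$ corresponding to the regular representation. Let $g=\dim R$ and $r=\rk R$, and let $\cR[1]$ be the non-punctual part of $R$. Since $\delta_1$ is a summand of $R$, we have $\dim\cR[1]\leq g-1$. As $R*R\simeq R^{\oplus g}$, Lemma \ref{rank} gives
\[
i_0+i_\infty=rg.
\]
The self-duality of $R$ says that $\mathrm{inv}^*\cR\simeq\cR^\vee$ generically. Translation does not change the isomorphism class of tame local monodromy at $0$ or $\infty$. Thus $i_v=\dim\End_{I_v}(\cR)$ for $v=0,\infty$.

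Put $b_v(\chi)=\dim(\cR\otimes\cK_\chi)^{I_v}$. These numbers count the Jordan blocks of the local monodromy with a given eigenvalue, so
\[
i_v\leq r\max_\chi b_v(\chi).
\]
By self-duality, $b_0(\chi)=b_\infty(\chi)$. The sheaf $\cR$ has no Kummer constituent. Hence the sum of the two spaces of invariants injects into $H^1_c(\Gm,\cR\otimes\cK_\chi)$, and this group has dimension $\dim\cR[1]$. Therefore $2b_v(\chi)\leq g-1$. We obtain $rg\leq r(g-1)$, so $r=0$.
\end{proof}

\begin{prop}\label{unique}
Let $P$ and $P'$ be moderate, with $P$ irreducible. If $P^{*k}\simeq P'^{*k}$, then $P'$ is a translate of $P$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the Tannakian group of $P\oplus P'$, which is reductive. The characters of $P$ and $P'$ have the same $k$-th power. On the irreducible variety $\Gamma^0$ they therefore differ by a constant root of unity, and evaluating at the identity shows that it is $1$. So $P$ and $P'$ have isomorphic restrictions to $\Gamma^0$.

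It follows that $P'$ embeds in $P*R$, where $R$ corresponds to the regular representation of $\Gamma/\Gamma^0$. By Lemma \ref{punctual}, $P*R$ is a sum of translates of $P$. As $\dim P'=\dim P$, the object $P'$ is one of them.
\end{proof}

\section{The Mellin transform}\label{mellin}

Let $\cD=\C[x,x^{-1}]\langle\theta\rangle$, where $\theta=x\,d/dx$. Put $s=\theta$ and $\tau=x^{-1}$, so that $\tau s=(s+1)\tau$. The Mellin transform of a holonomic $\cD$-module $M$ is
\[
\Mel(M)=\C(s)\otimes_{\C[s]}M.
\]
By \cite[\S1]{LS}, this is a difference module whose dimension is the Euler characteristic of $M$. The functor $\Mel$ is exact and essentially surjective, and it turns convolution into tensor product. It matches irreducible non-negligible modules with irreducible difference modules.

Consequently, geometric difference modules form a Tannakian subcategory of all difference modules. So do the modules all of whose constituents are geometric. Direct image under $x\mapsto x^m$ corresponds to replacing $\tau$ by $\tau^m$ and rescaling $s$. We write this operation as $V\mapsto V^{[m]}$. It preserves geometric modules, and on matrices it is $A\mapsto A^{[m]}$.

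\begin{lem}\label{regular}
Let $M$ be an irreducible holonomic $\cD$-module. If $\Mel(M)^{\otimes k}$ is the Mellin transform of a regular holonomic module, then $M$ is regular.
\end{lem}

\begin{proof}
Over the field of Puiseux series in $1/s$, every difference module has a filtration with quotients of rank one \cite[Chapter 6]{PS}. On each quotient, $\tau$ multiplies a basis vector by
\[
c\,s^\lambda\exp\Bigl(\sum_{0<\rho<1}b_\rho s^{-\rho}+O(1/s)\Bigr).
\]
The pairs $(\lambda,(b_\rho))$ are invariants of the module, which we call its irregular types. They lie in a $\Q$-vector space and add under tensor products.

The stationary phase formula for the Mellin transform \cite{Ga}, with the local computations of \cite{GS}, shows that a holonomic module is regular if and only if all irregular types of its Mellin transform vanish. (Irregularity at $0$ or $\infty$ produces $\lambda\neq0$, and irregularity at a point of $\Gm$ produces some $b_\rho\neq0$.) Now $k$ times an irregular type of $\Mel(M)$ is an irregular type of $\Mel(M)^{\otimes k}$, so it is zero.
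\end{proof}

\begin{lem}\label{lattice}
Let $A\in GL_N(\C(s))$ be geometric and let $a\in\C\setminus\Q$. For all large $i$, the matrix
\[
A(s+i-1)\cdots A(s-i+1)A(s-i)
\]
is regular and invertible at $s=a$.
\end{lem}

\begin{proof}
Let $V$ be the corresponding module, and let $\cO_\Q$ be the ring of rational functions whose finite poles are rational. We claim that $V$ has an $\cO_\Q$-lattice $L$ with $\tau L=L$. We may assume that $V=\Mel(M)$ with $M$ irreducible and geometric. The punctual case is clear.

Otherwise, let $u$ be a generator of $M$, and write its minimal operator as $\sum_{h=0}^dx^hb_h(\theta)$ with $b_0b_d\neq0$. The polynomials $b_0$ and $b_d$ are the indicial polynomials at $0$ and $\infty$. Their roots are rational, by the local monodromy theorem. So every $x^ju$ lies in the $\cO_\Q$-span of $u,\dots,x^{d-1}u$, and this span is the required lattice.

The given basis of $V$ is a basis of $L$ at all but finitely many points of $\C\setminus\Q$. In particular it is one at $a+i$ and at $a-i$ for large $i$. The lemma follows from $\tau^{2i}L=L$.
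\end{proof}

\section{Automorphic forms}

\subsection{Reduction modulo $p$}\label{setup}

Throughout Sections 4 to 6, $\cM$ is an irreducible perverse sheaf on $\Gm$ over $\C$ which is neither negligible nor punctual. We assume that
\[
\cM^{*k}=\bigoplus_j\cF_j^{\oplus m_j},
\]
with the $\cF_j$ irreducible, pairwise non-isomorphic and geometric.

Write $\cM=j_*\cL[1]$, where $\cL$ is a local system of rank $n$ on $U=\Gm\setminus S$ and $S$ is the set of singularities of $\cM$. Put
\[
a_v=a_v(\cM),\qquad N=\dim\cM=\sum_{v\in S}a_v.
\]
The set $S$ is not empty, so the group $Z=\{\zeta:\zeta S=S\}$ is finite. Let $\cL_1=\cL,\cL_2,\dots,\cL_h$ represent the isomorphism classes of the translates of $\cL$ by $Z$. We also fix a point $z\in U$.

The monodromy of $\cL$ is defined over a finitely generated ring. We may therefore choose $l$ and an identification $\C\simeq\bar\Q_l$ for which $\cL$ is an $l$-adic sheaf. We only consider reductions which are compatible with all of the above, under which the points of $S\cup\{0,\infty,z\}$ remain distinct and the stabilizer of $S$ remains $Z$. We keep the same letters for the reduced objects. By Abhyankar's lemma, the reduction of $\cL$ is tame and has the same local monodromy as $\cL$.

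\begin{lem}\label{descent}
The reduction of $\cL$ comes from a lisse sheaf over a finite field which has determinant of finite order and is pure of weight $0$.
\end{lem}

\begin{proof}
Choose a finite field over which the $\cF_j$ and the points of $S$ are defined. Every Frobenius conjugate of $\cM$ has the same $k$-th convolution power and the same singularities as $\cM$. By Proposition \ref{unique}, it is a translate of $\cM$ by an element of $Z$. So some power of Frobenius fixes $\cL$, which makes $\cL$ a geometrically irreducible Weil sheaf. A constant twist of it is an \'etale sheaf with determinant of finite order \cite[1.3.4, 1.3.14]{De}. That twist is pure of weight $0$ by \cite[Th\'eor\`eme VII.6]{Laf}.
\end{proof}

By Grothendieck's local monodromy theorem, the eigenvalues of the monodromy of $\cL$ at $0$ and $\infty$ are thus $e$-th roots of unity for some $e$. This is a statement about the complex local system. We fix $e$, and from now on also require $p\nmid e$.

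Given a reduction, choose a finite field $\F_{q_0}$ with $e\mid q_0-1$ over which all our objects are defined. Normalize the lisse sheaves $\cL_i$ and the perverse sheaves $\cF_j$ to be pure of weight $0$. The number $q$ will run through the powers of $q_0$. Implied constants may depend on everything fixed so far, but never on $q$, on a point or on an automorphic representation.

We write $t_P$ for the trace function of $P$, over the field indicated by its argument. If $P$ is perverse and pure of weight $0$, then $\overline{t_P}=t_{\DD P}$ \cite[Lemma 1.8.1]{K2}.

\subsection{The spectrum}

Let $F=\F_q(x)$, with ring of adeles $\A$. We define $K=\prod_vK_v\subset GL_n(\A)$ as follows.
\begin{itemize}
\item For $v$ in $U$, $K_v=GL_n(\cO_v)$.
\item For $v\in S$, $K_v$ consists of the elements of $GL_n(\cO_v)$ whose last row is $(0,\dots,0,1)$ modulo $\mathfrak m_v^{a_v}$.
\item For $v=0,\infty$, $K_v$ consists of the elements of the Iwahori subgroup whose diagonal entries are $e$-th powers modulo $\mathfrak m_v$.
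\end{itemize}
We give $K$ volume $1$. It contains the principal congruence subgroup $K(D)$, where
\[
D=[0]+[\infty]+\sum_{v\in S}a_v[v].
\]

For a closed point $v$ of $U$ and $0\leq b\leq n$, let $T_v^b$ be the Hecke operator of the diagonal matrix with $b$ entries equal to a uniformizer and the others equal to $1$. Let $T_v^{-b}$ be its adjoint. In terms of the Satake parameters $\alpha_{v,1},\dots,\alpha_{v,n}$, the eigenvalue of $T_v^{\pm b}$ is $q_v^{b(n-b)/2}$ times the $b$-th elementary symmetric function of the $\alpha_{v,i}^{\pm1}$. These operators generate a commutative $*$-algebra $\mathbb T$ of bounded operators on $L^2(GL_n(F)\backslash GL_n(\A)/K)$.

By \cite{MW2}, this space is a direct integral of spaces $\Pi^K$, where $\Pi$ is unitarily induced from a discrete automorphic representation of a Levi subgroup. If that representation is not cuspidal, then at every place $v$ of $U$ two Satake parameters of $\Pi$ have ratio $q_v$ \cite{MW1}.

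If it is cuspidal, we call $\Pi$ \emph{tempered}. In this case $\Pi$ is irreducible and generic. By \cite[VI.9, VI.10, VII.5]{Laf}, it corresponds to a semisimple lisse Weil sheaf $\sigma$ of rank $n$ on $U$, pure of weight $0$. The Frobenius eigenvalues of $\sigma$ are the Satake parameters of $\Pi$, and the correspondence is compatible with the local Langlands correspondence at every place. Every irreducible $\sigma$ with determinant of finite order comes from a cuspidal $\Pi$.

\begin{lem}\label{level}
Let $\Pi$ be tempered and unramified on $U$. Then $\Pi^K\neq0$ if and only if both of the following hold.
\begin{itemize}
\item The Artin conductor of $\sigma$ at each $v\in S$ is at most $a_v$.
\item At $0$ and $\infty$, the sheaf $\sigma$ is tame and the eigenvalues of inertia are $e$-th roots of unity.
\end{itemize}
\end{lem}

\begin{proof}
At $v\in S$ this is the theory of the conductor \cite{JPSS}. Let $v$ be $0$ or $\infty$. Then $\Pi_v^{K_v}\neq0$ if and only if $\Pi_v$ contains a character $\chi$ of the Iwahori subgroup which factors through the diagonal torus over $\F_q$ and satisfies $\chi^e=1$. By \cite{Ro}, this holds if and only if $\Pi_v$ is a subquotient of a principal series induced from an extension of such a $\chi$. Since $e\mid q-1$, this is equivalent to the second condition.
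\end{proof}

\subsection{A truncated trace}

Let $\Lambda$ be the finite set of integer sequences $\lambda_1\geq\dots\geq\lambda_n$ with
\[
0\leq\sum_i\lambda_i<n,\qquad\lambda_i-\lambda_{i+1}<\deg D.
\]
Put $E_\lambda=\bigoplus_i\cO(\lambda_i)$ on $\mathbb P^1$. Let $\Omega$ be the variety of pairs $(\lambda,\eta)$, where $\lambda\in\Lambda$ and $\eta$ is a trivialization of $E_\lambda|_D$.

Each $\omega\in\Omega(\F_q)$ defines a class in $GL_n(F)\backslash GL_n(\A)/K(D)$, and we choose a representative $g_\omega$. For $B\in\mathbb T$, viewed as a function on $GL_n(\A)$, put
\[
\Theta(B)=\sum_{\omega\in\Omega(\F_q)}\ \sum_{\gamma\in GL_n(F)}B(g_\omega^{-1}\gamma g_\omega).
\]
Finally, let
\[
c=\dim\Omega+\max_{\lambda\in\Lambda}\dim\End(E_\lambda),\qquad d=c+1.
\]
These two integers do not depend on the reduction.

\begin{prop}\label{measure}
There is a positive measure $\mu$ on the spectrum such that $\Theta(B)=\int B(\Pi)\,d\mu(\Pi)$, where $B(\Pi)$ is the eigenvalue of $B$. Its total mass is $O(q^c)$. The set of unitary constant twists of $\cL$ has mass at least $1$.
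\end{prop}

\begin{proof}
Let $\xi_\omega(g)=\sum_\gamma1_K(g_\omega^{-1}\gamma g)$. Then $\langle\varphi,\xi_\omega\rangle=\varphi(g_\omega)$ for $K$-invariant $\varphi$, and
\[
\Theta(B)=\sum_\omega\langle B\xi_\omega,\xi_\omega\rangle.
\]
We take for $\mu$ the sum of the spectral measures of the vectors $\xi_\omega$. The number $\|\xi_\omega\|^2$ is the order of a subgroup of $\mathrm{Aut}(E_\lambda)(\F_q)$, which gives the upper bound.

By Lemma \ref{level}, the cuspidal representation attached to $\cL$ contains a $K$-fixed form $\varphi\neq0$. Using the center, we find $\delta$ with $0\leq\delta<n$ such that the restriction $\varphi_0$ of $\varphi$ to bundles of degree $\delta$ is non-zero. The function $\varphi_0$ is an integral of unitary constant twists of $\varphi$, so it lies in the spectral subspace of the twists of $\cL$.

Suppose that a bundle $E=\bigoplus\cO(\lambda_i)$ has a gap $\lambda_i-\lambda_{i+1}\geq\deg D$. Split it at the gap as $E'\oplus E''$, with $E'$ the more positive part. Then $H^1(\mathbb P^1,\mathcal Hom(E'',E')(-D))=0$. So the value of $\varphi$ at $E$, with any level structure, equals a constant term of $\varphi$, which is zero.

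Thus the $g_\omega$ meet every double coset in the support of $\varphi_0$. Each double coset has volume at most $1$. The mass of the set of twists is therefore at least
\[
\sum_\omega|\varphi_0(g_\omega)|^2\big/\|\varphi_0\|^2\geq1.\qedhere
\]
\end{proof}

\section{A Hecke operator which detects roots}

\subsection{Power sums}

Let $r\geq1$, and let $y\in U(\F_{q^r})$ lie over a closed point $v$ of degree $r'$. We let $t_r(y)\in\mathbb T$ be the operator at $v$ with eigenvalue
\[
-q^{-r/2}\sum_i\alpha_{v,i}^{r/r'}.
\]
For $u\in\F_{q^r}^\times$, put
\[
f_{j,r}(u)=q^{-r}\sum_{\beta\in\F_{q^r}^\times}\bigl(t_{\cF_j}(u)-t_{\cF_j}(\beta^eu)\bigr).
\]
The purpose of the second term is to remove the contribution of Kummer summands of $\sigma$, which would otherwise be too large. We define
\[
H_{j,r}=\sum_{(y_1,\dots,y_k)\in U(\F_{q^r})^k}\overline{f_{j,r}(y_1\cdots y_k)}\;t_r(y_1)\cdots t_r(y_k).
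\]

Let $\Pi$ be tempered with $\Pi^K\neq0$, and let $\sigma$ be the corresponding sheaf. Let $P_\sigma$ be the sum of the non-negligible summands of $j_*\sigma[1](1/2)$. It is pure of weight $0$. By Lemma \ref{level} and (\ref{gos}), it is moderate and
\begin{equation}\label{dimbound}
\dim P_\sigma\leq N.
\end{equation}
The power $P_\sigma^{*k}$ is again pure of weight $0$. Put
\[
W_j(\sigma)=\Hom(P_\sigma^{*k},\cF_j)^\vee,
\]
where homomorphisms are taken over $\bar\F_p$. The dimension of this space is the multiplicity of $\cF_j$ in $P_\sigma^{*k}$. The Frobenius $\Fr$ of $\F_q$ acts on it with eigenvalues of absolute value $1$.

\begin{prop}\label{powersums}
For fixed $j$ and $r$, and for $\Pi$ as above,
\[
H_{j,r}(\Pi)=\tr(\Fr^r\mid W_j(\sigma))+O(q^{-1/2}).
\]
\end{prop}

\begin{proof}
For a function $f$ on $\F_{q^r}^\times$ and a character $\chi$, put $\hat f(\chi)=\sum_uf(u)\chi(u)$. If $P$ is reduced and pure of weight $0$, then $\hat t_P(\chi)$ is the trace of Frobenius on $H_c^0(\Gm,P\otimes\cK_\chi)$. By \cite[3.3.1]{De}, we get
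\begin{equation}\label{mellinbound}
|\hat t_P(\chi)|\leq\dim P\quad\text{for all }\chi.
\end{equation}
By construction, $\hat f_{j,r}(\chi)$ is zero if $\chi^e=1$, and is $(1-q^{-r})\hat t_{\cF_j}(\chi)$ otherwise.

Let $g(y)$ be the eigenvalue of $t_r(y)$ on $\Pi$, extended by zero to $S$. By Parseval's formula,
\[
H_{j,r}(\Pi)=q^{-r}\sum_{\chi^e\neq1}\hat g(\chi)^k\,\overline{\hat t_{\cF_j}(\chi)}.
\]
Let $\chi^e\neq1$. By Lemma \ref{level}, the Kummer constituents of $\sigma$ have order dividing $e$, so they have no cohomology after twisting by $\cK_\chi$. Accounting for the points of $S$, we find
\[
\hat g(\chi)=\hat t_{P_\sigma}(\chi)+O(q^{-1/2}).
\]
Moreover, $P_\sigma\otimes\cK_\chi$ has no inertia invariants at $0$ or $\infty$. For such $\chi$, the functor $H_c^0(\Gm,-\otimes\cK_\chi)$ is a fiber functor, compatible with Frobenius, on the category generated by $P_\sigma$ \cite[Chapter 4]{K3}. Writing $P=P_\sigma^{*k}$, we therefore have $\hat t_{P_\sigma}(\chi)^k=\hat t_P(\chi)$.

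By (\ref{mellinbound}), we may put back the $e$ missing characters at a cost of $O(q^{-1})$. A second application of Parseval's formula gives
\[
H_{j,r}(\Pi)=\sum_{u\in\F_{q^r}^\times}t_P(u)\,t_{\DD\cF_j}(u)+O(q^{-1/2}).
\]
The sum is the trace of $\Fr^r$ on $R\Gamma_c(\Gm,P\otimes\DD\cF_j)$. The cohomology of this complex in degree $i$ is dual to $\mathrm{Ext}^{-i}(P,\cF_j)$. It vanishes for $i>0$, equals $W_j(\sigma)$ for $i=0$, and has weights at most $-1$ for $i<0$.

It remains to bound the total dimension of this cohomology independently of $\sigma$. The object $P$ is moderate and $\dim P\leq N^k$. By (\ref{gos}), this bounds the number of its singularities, its Swan conductors and its punctual part. By Lemma \ref{rank}, $\rk P\leq knN^{k-1}$. The required bound follows from the Grothendieck--Ogg--Shafarevich formula.
\end{proof}

\subsection{The spectral gap}

Let $H_0\in\mathbb T$ be the operator at the place $z$ with eigenvalue
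\[
\prod_{i\neq i'}\bigl(1-q^{-1}\alpha_{z,i}/\alpha_{z,i'}\bigr).
\]
Let $\mathrm{e}_m(p_1,\dots,p_m)$ be the polynomial which expresses the $m$-th elementary symmetric function in terms of power sums. We put
\[
H=H_0\prod_j\mathrm{e}_{m_j}(H_{j,1},\dots,H_{j,m_j}).
\]

\begin{prop}\label{gap}
Let $\Pi$ belong to the spectrum.
\begin{enumerate}
\item If $\Pi$ is not tempered, then $H(\Pi)=0$.
\item If $\Pi$ is tempered and $\sigma$ is not geometrically isomorphic to any $\cL_i$, then $H(\Pi)=O(q^{-1/2})$.
\item If $\sigma$ is a unitary constant twist of $\cL$, then $|H(\Pi)|=1+O(q^{-1/2})$.
\end{enumerate}
\end{prop}

\begin{proof}
In the first case $H_0(\Pi)=0$. If $\Pi$ is tempered, then $H_0(\Pi)=1+O(q^{-1})$, and Proposition \ref{powersums} gives
\[
H(\Pi)=\prod_j\tr\bigl(\Fr\mid\wedge^{m_j}W_j(\sigma)\bigr)+O(q^{-1/2}).
\]
In the third case $\dim W_j(\sigma)=m_j$ for all $j$, so the product has absolute value $1$.

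For the second case, suppose that the product is non-zero. Then $\dim W_j(\sigma)\geq m_j$ for all $j$, so $\cM^{*k}$ is geometrically a summand of $P_\sigma^{*k}$. By (\ref{dimbound}), the two are isomorphic. By Proposition \ref{unique}, $P_\sigma$ is geometrically a translate of $\cM$. Its singularities lie in $S$, so the translation is by an element of $Z$. Its generic rank is $n$, so $\sigma$ has no other summand. Hence $\sigma$ is geometrically one of the $\cL_i$.
\end{proof}

For $y,y'\in U(\F_q)$, we define
\[
\Phi_q(y,y')=q^{1-n}\,\Theta\bigl((H^*H)^d\,T_y^1\,T_{y'}^{-1}\bigr).
\]

\begin{cor}\label{spectralside}
There are real numbers $w_i(q)\geq0$, with $w_1(q)\geq1/2$ for large $q$, such that
\[
\Phi_q(y,y')=\sum_{i=1}^hw_i(q)\,t_{\cL_i}(y)\overline{t_{\cL_i}(y')}+O(q^{-1}).
\]
\end{cor}

\begin{proof}
By Propositions \ref{measure} and \ref{gap}, $\Phi_q(y,y')$ is the integral of
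\[
|H(\Pi)|^{2d}\,t_\sigma(y)\overline{t_\sigma(y')}
\]
over the tempered spectrum. If $\sigma$ is geometrically isomorphic to $\cL_i$, it is a unitary constant twist of $\cL_i$, and the twist cancels in $t_\sigma(y)\overline{t_\sigma(y')}$. Let $w_i(q)$ be the integral of $|H(\Pi)|^{2d}$ over these $\sigma$. The lower bound on $w_1(q)$ follows from the same two propositions. On the rest of the spectrum the integrand is $O(q^{-d})$, so that part contributes $O(q^{c-d})=O(q^{-1})$.
\end{proof}

\section{Counting points}

We now compute $\Phi_q$ geometrically. The varieties and complexes in this section are defined over $\C$, before any reduction is chosen.

\subsection{Hecke data}

\begin{defn}
A \emph{Hecke datum} consists of the following.
\begin{itemize}
\item A complex variety $Y$ with an automorphism $w$ of finite order.
\item Closed subschemes $\Delta_1,\dots,\Delta_\kappa$ of $U\times Y$ which are finite \'etale over $Y$ and stable under $w$, and integers $b_1,\dots,b_\kappa$ with $|b_i|\leq n$.
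\item A finite family of pairs $(u_\iota,\cG_\iota)$, permuted by $\langle w\rangle$, where $u_\iota:Y\to\Gm$ is a morphism and $\cG_\iota$ is one of the $\cF_j$ or $\DD\cF_j$.
\end{itemize}
\end{defn}

The complex $\cG=\bigotimes_\iota u_\iota^*\cG_\iota$ is geometric and $w$-equivariant. After reduction, $w\Fr$ is the Frobenius of a twisted form of $Y$ over $\F_q$. If $\xi$ is one of its fixed points, then the divisors $\Delta_i(\xi)$ are defined over $\F_q$. We attach to the datum the operator
\[
\sum_{w\Fr(\xi)=\xi}\tr(w\Fr\mid\cG_\xi)\prod_{i=1}^\kappa\ \prod_{v\in\Delta_i(\xi)}T_v^{b_i}.
\]
The trace in this formula is a product over the orbits of $w$ on the indices $\iota$. An orbit of length $r$ contributes $t_{\cG_\iota}(u_\iota(\xi))$, taken over $\F_{q^r}$.

\begin{lem}\label{data}
There are finitely many Hecke data, independent of the reduction and of $q$, such that $(H^*H)^d$ is a linear combination of their operators with coefficients in $\Q[q^{\pm1/2}]$.
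\end{lem}

\begin{proof}
Combinations of this kind are stable under products, by taking products of data. They are stable under adjoints, by changing the signs of the $b_i$ and dualizing the $\cG_\iota$. So it is enough to treat $H_0$ and $H_{j,r}$. The operator $H_0$ is a fixed polynomial in the $T_z^b$ with coefficients in $\Q[q^{\pm1/2}]$, and we take $Y$ to be a point.

For $H_{j,r}$, we split the sum according to the degrees $r_1,\dots,r_k$ of $y_1,\dots,y_k$ over $\F_q$, which divide $r$. Let $Y$ be the variety of tuples
\[
(y_{i,a})_{1\leq i\leq k,\ a\in\Z/r_i}\ \text{ in }U,\qquad(\beta_a)_{a\in\Z/r}\ \text{ in }\Gm,
\]
such that, for each $i$, the points $y_{i,a}$ are distinct. Let $w$ shift the index $a$. The fixed points of $w\Fr$ are the tuples consisting of points $y_i$ of exact degree $r_i$ and an element $\beta\in\F_{q^r}^\times$.

The two terms of $\overline{f_{j,r}}$ are obtained from $\DD\cF_j$ and, respectively, the families of morphisms
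\[
u_a=\prod_iy_{i,a}\qquad\text{and}\qquad u_a=\beta_a^e\prod_iy_{i,a}\qquad(a\in\Z/r).
\]
Finally, $t_r(y_i)$ is a fixed polynomial, with coefficients in $\Q[q^{\pm1/2}]$, in the operators $T_v^b$ at the closed point $v=\{y_{i,a}\}_a$. Expanding these polynomials gives the required data.
\end{proof}

\subsection{Chains of modifications}

\begin{prop}\label{geometricside}
To each Hecke datum we can attach a geometric complex $\mathcal C$ on $U\times U$ over $\C$, with an action of $w$, which has the following property. For any reduction compatible with its construction, the operator $B$ of the datum satisfies
\[
\Theta(B\,T_y^1\,T_{y'}^{-1})=e^{-2n}\tr(w\Fr\mid\mathcal C_{(y,y')})\qquad\text{for }y,y'\in U(\F_q).
\]
\end{prop}

\begin{proof}
We first describe the level structure. Let $G_D$ be the Weil restriction of $GL_n$ from $D$. Let $J$ be the product of the following varieties:
\begin{itemize}
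\item for $v\in S$, the subgroup of $GL_n(\cO/\mathfrak m_v^{a_v})$ of matrices with last row $(0,\dots,0,1)$;
\item for $v=0,\infty$, the variety of pairs $(t,u)$, with $t$ an invertible diagonal matrix and $u$ an upper unitriangular matrix.
\end{itemize}
Let $\rho:J\to G_D$ be the inclusion on factors of the first kind and $(t,u)\mapsto t^eu$ on the others. Then $\rho$ maps $J(\F_q)$ onto $K/K(D)$, with fibers of cardinality $e^{2n}$.

A modification of type $b\geq0$ of a vector bundle $E$ along an \'etale divisor $\Delta$ is a subsheaf $E'$ such that $E/E'$ is locally free of rank $b$ on $\Delta$. For type $-b$, we exchange the roles of $E$ and $E'$. Let $X$ classify the following:
\begin{itemize}
\item points $\xi\in Y$, $(y,y')\in U\times U$, $(\lambda,\eta)\in\Omega$ and $\epsilon\in J$;
\item a chain of bundles $E_0=E_\lambda,E_1,\dots,E_{\kappa+2}$ on $\mathbb P^1$, obtained by successive modifications of types $b_1,\dots,b_\kappa,1,-1$ along $\Delta_1(\xi),\dots,\Delta_\kappa(\xi),y,y'$;
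\item an isomorphism $\gamma:E_0\to E_{\kappa+2}$ whose restriction to $D$ has matrix $\rho(\epsilon)$ in the trivialization $\eta$.
\end{itemize}
The last condition makes sense because all the bundles agree near $D$.

The chains form a tower of Weil restrictions of Grassmannian bundles. The isomorphisms $\gamma$ form an affine scheme of finite type over this tower. So $X$ is quasi-projective. Since the $\Delta_i$ are stable under $w$, the automorphism $w$ acts on $X$ by changing only $\xi$. Let $\pi:X\to U\times U$ be the projection, and let $\mathcal C$ be $R\pi_!$ of the pullback of $\cG$. This complex is geometric by Section \ref{origin}.

Fix $\xi$ with $w\Fr(\xi)=\xi$, and fix $\omega\in\Omega(\F_q)$. Let $B'$ be the product of $T_y^1T_{y'}^{-1}$ with the Hecke operators attached to $\xi$. By the dictionary between adeles and vector bundles, the sum
\[
\sum_{\gamma\in GL_n(F)}B'(g_\omega^{-1}\gamma g_\omega)
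\]
counts the chains over $\F_q$ together with an isomorphism $\gamma$ whose matrix along $D$ lies in $K/K(D)$. So the left side of the desired formula is $e^{-2n}$ times the sum of $\tr(w\Fr\mid\cG_\xi)$ over the fixed points of $w\Fr$ in $\pi^{-1}(y,y')$. We conclude by the Grothendieck--Lefschetz formula for the twisted form of this fiber.
\end{proof}

\section{Proof of the main theorems}

\begin{prop}\label{perverse}
Let $\cM$ be an irreducible non-negligible perverse sheaf on $\Gm$ over $\C$. If $\cM^{*k}$ is geometric, then $\cM$ is geometric.
\end{prop}

\begin{proof}
Punctual sheaves are geometric, so we may use the notation of Section \ref{setup}. Take the finitely many Hecke data of Lemma \ref{data}, and the complexes $\mathcal C$ which Proposition \ref{geometricside} attaches to them. Now choose a reduction compatible with their construction.

On the special fiber, choose a dense open subset $O\subset U\times U$ on which the cohomology sheaves of all the complexes $\mathcal C$ are lisse. Decompose these sheaves into eigenspaces for $w$. They are mixed, by \cite{De}. After enlarging $q_0$, each of their irreducible constituents is a constant twist of one of finitely many sheaves $\cH_1,\dots,\cH_g$. We can take the $\cH_a$ to be geometrically irreducible, pairwise geometrically non-isomorphic and pure of weight $0$.

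By Lemma \ref{data} and Proposition \ref{geometricside}, there are complex numbers $c_a(q)$ such that $\Phi_q=\sum_ac_a(q)t_{\cH_a}$ on $O(\F_q)$. Corollary \ref{spectralside} then gives
\begin{equation}\label{compare}
\sum_{a=1}^gc_a(q)\,t_{\cH_a}-\sum_{i=1}^hw_i(q)\,t_{\cL_i\boxtimes\cL_i^\vee}=O(q^{-1})\quad\text{on }O(\F_q).
\end{equation}

Suppose that no $\cL_i\boxtimes\cL_i^\vee$ is geometrically isomorphic on $O$ to any $\cH_a$. Then the $g+h$ sheaves in (\ref{compare}) are geometrically irreducible and pairwise distinct. By \cite[3.3.1]{De}, the Gram matrix of their trace functions, for $q^{-2}$ times the counting measure, tends to the identity as $q\to\infty$. For large $q$, the norm of the left side of (\ref{compare}) is therefore at least $w_1(q)/2\geq1/4$. The norm of the right side tends to $0$, a contradiction.

Hence some $(\cL_i\boxtimes\cL_i^\vee)[2]$ is a constituent of the perverse cohomology of some $\mathcal C$ over $\bar\F_p$. By the choice of the reduction, the same holds over $\C$. So $\cL_i\boxtimes\cL_i^\vee$ is geometric. Restricting to $U\times\{z\}$ shows that $\cL_i$ is geometric. The same then holds for its translate $\cL$, and for $\cM=j_*\cL[1]$.
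\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Galois group of $V$ maps with finite kernel onto that of $V^{\otimes k}$, which is reductive. So $V$ is semisimple, and we may assume that it is irreducible. Write $V=\Mel(M)$ with $M$ irreducible. By Lemma \ref{regular}, $M$ is regular, so it corresponds to an irreducible non-negligible perverse sheaf $\cM$. By Section \ref{mellin}, the constituents of $\cM^{*k}$ correspond to those of $V^{\otimes k}$, so they are geometric. Now apply Proposition \ref{perverse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gfunctions}]
We must show that all constituents of $\cD f$ are geometric. By the theorems of Chudnovsky and Katz, the minimal operator of $f$ is Fuchsian with rational exponents; see \cite{DGS}. So the negligible constituents of $\cD f$, and of its direct images under $x\mapsto x^m$, are Kummer modules of finite order. These are geometric.

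Let $\mathcal S$ be the $\C(s)$-algebra of germs at $+\infty$ of complex sequences, and put $a=(a_n)\in\mathcal S$. Then $V=\Mel(\cD f)$ is the span of the shifts of $a$. Let $W$ be the span of the shifts of $a^k$. It is a subquotient of $V^{\otimes k}$, and its constituents are geometric by hypothesis.

The Picard--Vessiot ring of $V$ is a finite product of domains, and it can be taken to be a subring of $\mathcal S$ containing $a$ \cite[Corollary 1.16 and Proposition 4.1]{PS}. Let $\Gamma$ be its Galois group, and let $\Gamma_1$ be the kernel of the map from $\Gamma$ to the Galois group of $W$. Then $\Gamma_1$ fixes $a^k$. This element has only finitely many $k$-th roots in the Picard--Vessiot ring, so $\Gamma_1^0$ fixes $a$. Being normal, $\Gamma_1^0$ also fixes all the $\Gamma$-conjugates of $a$. These span the solutions of the minimal recurrence of $a$. Hence $\Gamma_1^0$ is trivial and $\Gamma_1$ is finite.

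Let $m=[\Gamma:\Gamma^0]$. The Galois group of $V^{[m]}$ is $\Gamma^0$ \cite[Corollary 1.17 and Proposition 1.20]{PS}. The finite normal subgroup $\Gamma_1\cap\Gamma^0$ of $\Gamma^0$ is central, so it acts by scalars on each irreducible constituent $V'$ of $V^{[m]}$. Some tensor power of $V'$ thus lies in the Tannakian category generated by $W^{[m]}$. This power is semisimple, so it is geometric.

By Theorem \ref{main}, $V'$ is geometric. Therefore the direct image of $\cD f$ under $x\mapsto x^m$ is geometric. The pullback of this direct image contains $\cD f$ as a summand, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
By Hilbert's Theorem 90, $A$ has a lift $\tilde A\in\tilde G(\C(s))$. Then $B=\tilde A^{[m]}$ lifts the geometric element $A^{[m]}$. The degree of the rational function $\phi=\nu(B)$ is divisible by $m$.

Let $a\in\C\setminus\Q$, and let $\cO_a$ be the local ring at $a$. We apply Lemma \ref{lattice} to $A^{[m]}$, in a faithful representation of $G$. For large $i$, the image in $G$ of
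\[
B(s+i-1)\cdots B(s-i)
\]
lies in $G(\cO_a)$. The map $\tilde G(\cO_a)\to G(\cO_a)$ is surjective. So this product is an element of $\tilde G(\cO_a)$ times an element of the central subgroup $\C(s)^\times$. Applying $\nu$, we see that the total order of $\phi$ along $a+\Z$ is divisible by $m$.

We can therefore find $u\in\C(s)^\times$ such that $\nu(uB)=u^m\phi$ has degree zero and has total order zero along every coset $a+\Z$ with $a\notin\Q$. Up to a factor of the form $g(s+1)/g(s)$, this function is
\[
c_0\prod_i\frac{s-\alpha_i}{s-\beta_i}\qquad\text{with }c_0\in\C^\times\text{ and }\alpha_i,\beta_i\in\Q.
\]
The constant $c_0$ defines the Mellin transform of a punctual module. Each of the other factors defines the Mellin transform of a first order equation with a solution $x^\alpha(1-x)^\beta$, where $\alpha,\beta\in\Q$. So $\nu(uB)$ is geometric, and hence so is the image of $uB$ in $G\times\Gm$.

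The map $\tilde G\to G\times\Gm$ is surjective, with central kernel $\mu_m$. If $r$ is an irreducible representation of $\tilde G$, then $r^{\otimes m}$ factors through $G\times\Gm$. So the $m$-th tensor power of the difference module defined by $r(uB)$ is geometric. By Theorem \ref{main}, the module itself is geometric. Thus $uB$ is a geometric lift of $A^{[m]}$.
\end{proof}

\end{document}
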